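\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[leqno]{amsmath}
\usepackage{amssymb,amsthm,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}
\newcommand{\R}{\mathbb R}
\newcommand{\fa}{\mathfrak a}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\WF}{\operatorname{WF}}
\newcommand{\supp}{\operatorname{supp}}
\renewcommand{\Re}{\operatorname{Re}}
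\renewcommand{\Im}{\operatorname{Im}}

\title{Hearing the Shape of a Fractional Drum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that two generic strictly convex analytic plane domains are congruent if their Dirichlet fractional Laplacians, of some order $0<m<2$, have the same eigenvalues. No symmetry is assumed. The proof rests on a trace formula in which the classical Poisson relation fails: a ray that meets the boundary at a right angle can restart from any other boundary point, and the spectrum records the length of this jump.
\end{abstract}

Two-term spectral asymptotics show that the eigenvalues of a fractional Laplacian determine the area and the perimeter of a domain. Our aim is to recover the domain itself. The main results are the trace formula (Theorem~\ref{t:trace}) and the uniqueness theorem (Theorem~\ref{t:main}). For the ordinary Laplacian the analogue of the uniqueness theorem is, to our knowledge, open.

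\section{Problem set-up}

Throughout, $X\subset\R^2$ is a bounded convex domain whose boundary $Y$ is smooth and has curvature $\varkappa>0$. Fix $0<m<2$. Let $\Lambda$ be the operator in $L^2(X)$ given by the form $\|(-\Delta)^{m/4}u\|^2$ on $\{u\in H^{m/2}(\R^2):\supp u\subset\bar X\}$. Write its eigenvalues as $k_j^m$ and put
\begin{equation}
\sigma(t)=\sum_j e^{-itk_j},\qquad K_{xy}=|x-y|^{-2-m}.
\end{equation}
We parametrize $Y$ by arclength, but $|x-y|$ always means the distance in the plane.

A \emph{normal orbit} is an unoriented billiard path which meets $Y$ at a right angle at its two ends and at no vertex in between. Its ends are its \emph{feet}. It is a \emph{chord} if it consists of one segment. The two feet of an orbit are distinct, and different orbits have different feet.

The \emph{ray matrix} of a path joining two feet is the product, from right to left along the path, of the factors
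\[
\begin{pmatrix}1&l\\0&1\end{pmatrix},\qquad
\begin{pmatrix}1&0\\-2\varkappa/\cos\phi&1\end{pmatrix},\qquad
\begin{pmatrix}1&0\\-\varkappa&1\end{pmatrix}.
\]
They stand for a segment of length $l$, a reflection at angle $\phi$ to the normal, and each of the two ends. Let $C_{\rm path}$ be the lower left entry, and let $H$ be the Hessian of the length as a function of all vertices, ends included. The recursion for tridiagonal determinants gives
\begin{equation}\label{hess}
\det H=C_{\rm path}\prod\cos^2\phi_j\Big/\prod l_j .
\end{equation}
For a normal orbit run from $x$ to $y$, write the ray matrix as $\left(\begin{smallmatrix}a&B\\C&b\end{smallmatrix}\right)$, so that $ab-BC=1$. Reversal exchanges $a$ and $b$. If $ab=\cos^2\omega$, the path which starts at $x$ and runs $n$ times back and forth along the orbit has $C_{\rm path}=C_n$, where
\begin{equation}\label{Cn}
C_n=C\,\frac{\sin n\omega}{\sin\omega}\quad(n\text{ odd}),\qquad
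C_n=\frac{aC}{\cos\omega}\,\frac{\sin n\omega}{\sin\omega}\quad(n\text{ even}).
\end{equation}
In particular $C_2=2aC$ and $C_3=(4ab-1)C$.

\begin{definition}\label{d:gen}
The domain $X$ is \emph{generic} if the following hold.
\begin{enumerate}[label=(G\arabic*)]
\item The lengths of the normal orbits, the lengths of the unoriented primitive periodic orbits with no right-angle reflection, and the perimeter are linearly independent over $\mathbb Q$.
\item For a normal orbit of length $\ell$ with feet $x,y$ we have $ab\ne\cos^2\omega$ for all $\omega\in\pi\mathbb Q$. Unless the orbit is a chord, $|B|K_{xy}^2\ne\ell^{-3-2m}$.
\item No four feet lie on a circle.
\item For two different normal orbits, with data $x,y,a,b$ and $\tilde x,\tilde y,\tilde a,\tilde b$,
\[
K_{x\tilde x}+zK_{y\tilde x}+\tilde zK_{x\tilde y}+z\tilde zK_{y\tilde y}\neq0
\quad\text{whenever } z^8=(a/b)^2,\ \tilde z^8=(\tilde a/\tilde b)^2 .
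\]
\end{enumerate}
\end{definition}

\begin{remark}\label{r:set}
\begin{enumerate}[label=(\roman*),wide]
\item Generic domains form a residual set among analytic domains, and each of them has infinitely many normal orbits. Both facts are proved in Appendix~\ref{app}.
\item Near grazing, a segment at angle $\eta$ to $Y$ has length $\asymp\eta$, and the next angle is $\eta+O(\eta^2)$. Hence paths of bounded length which start from a compact set of transversal directions stay uniformly transversal.
\item By (G2) and \eqref{Cn}, every billiard path joining two feet is a nondegenerate critical point of the length. By (ii), only finitely many of them have length below a given bound.
\end{enumerate}
\end{remark}

Let $\cL$ be the set of lengths of closed billiard trajectories, including the multiples of the perimeter. Let $\Sigma$ be the additive semigroup generated by the lengths of the normal orbits. Both sets are closed in $(0,\infty)$. Below, $\delta>0$ is an exponent depending only on $m$, which may decrease from line to line.

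\section{Preliminary analysis}

We first replace the nonlocal problem by the Helmholtz equation with a nonlocal boundary condition. Put $\mu=m/2$ and define $\psi$ on $\mathbb C\setminus(-\infty,0]$ by
\begin{equation}\label{psi}
\frac1{\psi(z)}=\frac{\mu}{z^\mu-1}-\frac1{z-1}
=\frac\mu\pi\int_0^\infty\frac{t^\mu\sin\pi\mu}{|t^\mu e^{i\pi\mu}-1|^2}\,\frac{dt}{t+z}.
\end{equation}
The second equality is Cauchy's formula, since the poles at $z=1$ cancel. Thus $\psi$ is the reciprocal of a Stieltjes function, and so it is a complete Bernstein function \cite[Ch.~7]{SSV}. Moreover
\[
\psi(z)=\frac1{1-\mu}+\frac{\mu z^\mu}{(1-\mu)^2}+O(|z|^{\mu+\delta})\quad(z\to0),\qquad
\psi(z)=\frac{z^\mu}\mu+O(|z|^{\mu-\delta})\quad(z\to\infty),
\]
and these expansions can be differentiated. Subordination gives a radial function $\nu>0$ on $\R^2$ with
\begin{equation}\label{levy}
(\psi(-h^2\Delta)w,w)=\psi(0)\|w\|^2+\tfrac12\iint|w(p)-w(q)|^2\nu_h(p-q)\,dp\,dq,
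\end{equation}
where $\nu_h=h^{-2}\nu(\cdot/h)$. Taking Fourier transforms of the expansions we get, with $c_0>0$,
\begin{equation}\label{nu}
\nu(p)\asymp|p|^{-2-m},\qquad|\nabla\nu|\le\frac{C\nu}{|p|},\qquad
\nu(p)=c_0|p|^{-2-m}\bigl(1+O(|p|^{-\delta})\bigr)\quad(p\to\infty).
\end{equation}

Let $k$ lie in a narrow sector $|\arg k|\le\epsilon_0$, $|k|\ge1$, and put $h=1/|k|$. On the space $\cW=\{w\in H^{m/2}(\R^2):w|_{X^c}\in H^1\}$ consider the form
\begin{equation}
\fa_k(w)=\int_{X^c}\bigl(k^{-2}|\nabla w|^2-|w|^2\bigr)+(\psi(-k^{-2}\Delta)w,w).
\end{equation}
The key fact is that $\psi\ge\psi(0)>1$ on $[0,\infty)$. Hence $\fa_{|k|}(w)\ge c\|w\|^2$, and we use $\fa_{|k|}^{1/2}$ as the norm of $\cW$. For small $\epsilon_0$ the form $\fa_k$ is uniformly bounded and coercive in this norm.

Let $\gamma w$ be the trace on $Y$ taken from $X^c$. Let $Pf\in\cW$ be the function with trace $f$ such that $\fa_k(Pf,w)=0$ whenever $\gamma w=0$. Define $N=N(k)$ by
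\[
(Nf,\gamma w)=k\,\fa_k(Pf,w).
\]
Write $H^l_h$ for the Sobolev spaces with weight $\langle hD\rangle^l$. By the trace theorem, $N:H_h^{1/2}(Y)\to H_h^{-1/2}(Y)$ is holomorphic and bounded, and
\begin{equation}\label{coer}
\Re(Nf,f)\ge c\|f\|^2_{H_h^{1/2}} .
\end{equation}
For real $k$ it is symmetric.

Let $\cD(k)$ be the Dirichlet-to-Neumann map of $\Delta+k^2$ in $X$, with the outer normal. Put
\[
\cM=\cD(k)+kN,\qquad\cM_0=\cD(0)+kN,\qquad\cB=\cM\cM_0^{-1}.
\]
The operator $\cM_0$ is invertible by \eqref{coer}. Since $\cD(k)-\cD(0)$ maps $H^{1/2}$ to $H^{3/2}$, the operator $\cB-1$ is of trace class in $H^{-1/2}(Y)$. Let $\sigma_D$ be the analogue of $\sigma$ for the Dirichlet Laplacian.

\begin{proposition}\label{p:det}
For $|\Im k|\ge\frac12$ the operators $\cM^{\pm1}$ are polynomially bounded. If $\varphi\in C_0^\infty(0,\infty)$ and $\hat\varphi(k)=\int e^{-itk}\varphi(t)\,dt$, then as $\lambda\to+\infty$
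\begin{equation}\label{contour}
\int e^{i\lambda t}\varphi\,(\sigma-\sigma_D)\,dt
=-\frac1{2\pi i}\int_{k_0+i}^{\infty+i}\hat\varphi(k-\lambda)\Tr(\cB'\cB^{-1})\,dk+O(\lambda^{-\infty}),
\end{equation}
where $k_0$ is a large constant.
\end{proposition}

\begin{proof}
On pairs $(V,w)\in H^1(\R^2)\times H^{m/2}(\R^2)$ with $V=w$ in $X^c$, consider the form
\[
((-k^{-2}\Delta-1)V,V)+(\psi(-k^{-2}\Delta)w,w).
\]
We take its Schur complement in two ways.

First use the variables $V$ and $u=V-w$. Here $u$ runs over the form domain of $\Lambda$. With $z=|\xi|^2/k^2$, the block of $V$ is the invertible Fourier multiplier $z-1+\psi(z)$. By \eqref{psi},
\[
\psi-\frac{\psi^2}{z-1+\psi}=\frac{z^\mu-1}{\mu}.
\]
So the Schur complement is $\mu^{-1}(k^{-m}\Lambda-1)$.

Next write the form as $\int_X(k^{-2}|\nabla V|^2-|V|^2)+\fa_k(w)$, where $V|_Y=\gamma w$, and eliminate the pairs with zero trace. Their block is the direct sum of the Dirichlet Helmholtz operator and an invertible operator. The Schur complement is $k^{-2}\cM$.

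The resolvent bounds for $\Lambda$ and for the Dirichlet Laplacian now give polynomial bounds for $\cM^{\pm1}$ and $\Tr\cB'\cB^{-1}$. By Weyl's law these bounds also hold on some vertical segment in each unit interval of the real axis.

Multiplicities of meromorphic Fredholm families are additive under products \cite{GS}. Therefore the order of $\det\cB$ at $k$ equals the multiplicity of $k^m$ for $\Lambda$ minus the multiplicity of $k^2$ for the Dirichlet Laplacian. Apply the residue theorem in the half-strip $|\Im k|\le1$, $\Re k\ge k_0$. Its left end contributes $O(\lambda^{-\infty})$. So does its lower side, which can be moved to the ray $\arg k=-\epsilon_0$ because $\supp\varphi\subset(0,\infty)$.
\end{proof}

The \emph{symbol} of an operator $A$ on $Y$ is $A(x,j)=e^{-ijx}Ae^{ijx}$, where $j\in(2\pi/|Y|)\mathbb Z$. We write $A\in\cS^l$ if, for all $\alpha,\beta,\kappa$,
\begin{equation}\label{class}
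|\partial_x^\alpha\Delta_j^\beta(k\partial_k)^\kappa A(x,j)|\le C\langle hj\rangle^l\langle j\rangle^{-\beta}.
\end{equation}
Here $\Delta_j$ is the difference operator. Such operators are classical pseudodifferential operators, uniformly in $h$. They are semiclassical ones only where $hj\neq0$.

\begin{proposition}\label{p:class}
$N\in\cS^1$. If $A\in\cS^1$ satisfies \eqref{coer}, then $A^{-1}\in\cS^{-1}$.
\end{proposition}

\begin{proof}
Put $\theta=e^{2\pi ix/|Y|}$ and $Z=\partial_x$. As in Beals' criterion \cite{Be}, \eqref{class} is equivalent to the uniform boundedness of
\begin{equation}\label{beals}
Z^{\beta'}\ad_\theta^\beta\,\ad_Z^\alpha\,(k\partial_k)^\kappa A,\qquad\beta'\le\beta,
\end{equation}
from $H_h^{l/2}$ to $H_h^{-l/2}$. (To obtain \eqref{class}, apply these operators to $e^{ijx}$.) Property \eqref{beals} passes to a bounded inverse. Indeed, one expands by Leibniz' rule and commutes each factor $Z$ to a factor containing $\ad_\theta$. This proves the second claim.

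Extend $\theta$ and $Z$ smoothly to $\R^2$ with compact supports. The flow of $Z$ preserves $X$ and $\cW$. Let $\mathfrak A:\cW\to\cW^*$ be the operator of the form $\fa_k$. We check that it satisfies \eqref{beals}.

The part of $\psi(|\xi|^2/k^2)$ with $|\xi|\le1$ is uniformly smoothing. The rest has derivatives of order $\beta$ bounded by $C\langle h\xi\rangle^m\langle\xi\rangle^{-\beta}$. So the usual calculus applies to this term.

In the local term, $\ad_Z$ only changes the smooth coefficients, because $Z$ is tangent to $Y$. Each $\ad_\theta$ removes one derivative, and $Z$ can be put in its place after an integration by parts, which gives no boundary term. Derivatives in $k$ are bounded by Cauchy's estimates in a smaller sector.

Thus $\mathfrak A^{-1}$ satisfies \eqref{beals}. Hence so does $N^{-1}=k^{-1}\gamma\mathfrak A^{-1}\gamma^*$, and therefore so does $N$.
\end{proof}

\section{Propagation of singularities near the boundary}

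In this section $k=\tau+i$ and $h=1/\tau$. A polynomially bounded family $A(k)$, cut off to large $\tau$, defines an operator on $\R\times Y$ which sends $e^{-it\tau}f$ to $e^{-it\tau}A(k)f$. Wave front sets are taken in $\tau>0$. Their points are written $(t,x,\xi)$, where $\xi$ is the tangential frequency divided by $\tau$.

The families $\cD$ and $\cM^{\pm1}$ send no singularity to an earlier time, as one sees by moving the contour up in the sector. Compositions therefore involve only bounded time intervals. An operator in $\cS^l$ is microlocal where $\xi\ne0$. At $\xi=0$ it preserves $t$ and $\xi$, but it may change $x$.

This suggests the following definition of a \emph{trajectory}.
\begin{itemize}
\item A point with $|\xi|<1$ moves by the billiard map, and $t$ increases by the length of each segment.
\item A point with $\xi=0$ may also \emph{jump}, at constant $t$, to any other point with $\xi=0$.
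\item A point with $|\xi|=1$ glides along $Y$ with unit speed.
\item A point with $|\xi|>1$ is a whole trajectory, of duration zero.
\end{itemize}

We use the classical theory of the Dirichlet problem for the wave equation in a strictly convex domain \cite{AM,GM}, \cite[Ch.~24]{Ho}. It gives the following facts.

The singularities of the forward solution lie on the forward reflected or gliding rays issued from the singularities of the boundary data. In particular $\cD$ propagates singularities along trajectories without jumps. Also, $\sigma_D$ is smooth on $(0,\infty)\setminus\cL$.

For $|\xi|>1$, $\cD$ is pseudodifferential with principal symbol $k(\xi^2-1)^{1/2}$. On a compact part of $|\xi|<1$ we have, microlocally,
\begin{equation}\label{DtN}
\cD(1+F)=k(L_-+L_+F).
\end{equation}
Here $L_\pm$ are $h$-pseudodifferential operators with principal symbols $\pm i(1-\xi^2)^{1/2}$. The Fourier integral operator $F$ carries a wave across $X$ once. Its kernel is
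\begin{equation}\label{F}
F(y,x)=\bigl(2\pi ih|x-y|\bigr)^{-1/2}e^{ik|x-y|}\bigl(\cos\phi+O(h)\bigr),
\end{equation}
where $\phi$ is the angle between $y-x$ and the inner normal at $x$.

We cut off $F$ and $L_\pm$ near $|\xi|=1$, outside whichever compact set is in use. For large $\tau$, $N+L_-$ satisfies \eqref{coer}. So we can define the \emph{reflection operator}
\begin{equation}\label{R}
R=-(N+L_-)^{-1}(N+L_+)\in\cS^0 .
\end{equation}
Then \eqref{DtN} gives, microlocally,
\begin{equation}\label{factor}
\cM=k(N+L_-)(1-RF)(1+F)^{-1}.
\end{equation}
Since $F$ delays by a positive time, Neumann series in $F$ terminate on bounded time intervals.

\begin{theorem}\label{t:prop}
The operator $\cM^{-1}$ propagates singularities only along forward trajectories.
\end{theorem}

\begin{proof}
Let $g$ have compact support and put $f=\cM^{-1}g$. Suppose that no backward trajectory from a point $\rho$ meets $\WF(g)$. This is an open condition on $\rho$. We show that $\rho\notin\WF(f)$. The statement for the kernel then follows as usual by the closed graph theorem.

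(a) If $|\xi|>1$, then $\cM$ is pseudodifferential at $\rho$, and it is elliptic by \eqref{coer}.

(b) Let $|\xi|<1$. On bounded time intervals the backward trajectories stay in a compact part of $|\xi|<1$, by Remark~\ref{r:set}(ii). There
\[
f=k^{-1}(N+L_-)^{-1}\bigl(g-(\cD-kL_-)f\bigr),
\]
and $\cD-kL_-$ delays by a positive time. Since $f$ has no singularities in the far past, the claim follows by induction on time.

(c) Let $\rho$ be glancing, say $\rho=(0,0,1)$. Let $v$ be the forward solution in $\R\times X$ with boundary value $f$. By (a), (b) and the Dirichlet theory, the singularities of $v$ near the backward gliding ray lie in $\{y=0,\ \xi=1\}$, where $y$ is the distance to $Y$.

Let $u$ be $v$ cut off to $y\le\epsilon$ and to frequencies in $t$ and $x$ within $\epsilon/h$ of $1/h$. Near the ray, $u$ satisfies the wave equation and the homogeneous boundary condition up to $O(h^\infty)$. The shift $k=\tau+i$ adds only lower order terms. We lift $x$ to $\R$ and put
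\[
\Phi=\eta-t-A_1(x-t)^2,\qquad \omega=e^{-A_2/\Phi}\,1_{\Phi>0},\qquad \zeta^2=d\omega/d\Phi .
\]
Fix a time before $\supp g$, and insert a cutoff there; it produces only negligible terms. Choose $\eta>0$ small and $A_1$ large, so that after this time $\{\Phi\geq0\}$ lies in the neighbourhood of the ray just described. Note that $(\partial_t+\partial_x)\Phi=-1$ and $\omega\le CA_2^{-1}\zeta^2$.

Let $E$ denote $\|u\|^2+\|h\partial_yu\|^2+h\|u|_Y\|^2$, taken over a slightly larger region. Apply Green's formula with test function $\zeta^2u$ and take the real part. The tangential part of the wave symbol is $O(\epsilon)$ on the support of the cutoffs. So \eqref{coer} gives
\[
\|\zeta h\partial_yu\|^2+h\|\zeta u|_Y\|^2\le C\epsilon\|\zeta u\|^2+C'hE+O(h^\infty).
\]
Now use the test function $\omega u$, take the imaginary part and divide by $h$. The principal interior term is $2((\partial_t+\partial_x)\omega\cdot u,u)$, up to $O(\epsilon)\|\zeta u\|^2$. On the boundary, $N$ is a semiclassical operator with $N-N^*=O(h)$. Therefore
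\[
\|\zeta u\|^2\le C(\epsilon+A_2^{-1})\|\zeta u\|^2+Ch\|\zeta u|_Y\|^2+C'hE+O(h^\infty).
\]
The constants $C$ do not depend on $\epsilon$ or $A_2$. Take $\epsilon$ small and $A_2$ large. Then the two estimates improve the bound on $E$ by a factor $h$ on compact subsets of $\{\Phi>0\}$. We iterate, decreasing $\eta$ slightly at each step, and get $u=O(h^\infty)$ near $\rho$.
\end{proof}

\begin{corollary}\label{c:poisson}
\begin{enumerate}[label=(\roman*),wide]
\item The singular support of $\sigma$ in $(0,\infty)$ is contained in $\cL\cup\Sigma$.
\item Let $T\notin\cL$, and let $\varphi$ be supported near $T$. Then, for $n_0$ large,
\begin{equation}\label{sum}
\int e^{i\lambda t}\varphi\,\sigma\,dt=\frac1{2\pi}\int_{k_0+i}^{\infty+i}\widehat{t\varphi}(k-\lambda)\sum_{n\le n_0}\frac1n\Tr(RF)^n\,dk+O(\lambda^{-\infty}).
\end{equation}
Only microlocal neighbourhoods of closed trajectories with length in $\supp\varphi$ contribute to the right-hand side.
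\end{enumerate}
\end{corollary}

\begin{proof}
In the region $|\xi|\ge2$ the operator $\cB'\cB^{-1}$ is pseudodifferential, of order $-2$ in $x$. This part of its trace is a symbol in $\tau$, and it contributes $O(\lambda^{-\infty})$ to \eqref{contour}. By Theorem~\ref{t:prop}, the rest is singular only at lengths of closed trajectories. A closed trajectory with a jump is a union of normal orbits. This proves (i).

In case (ii), all closed trajectories concerned have jumps. So they lie in a compact part of $|\xi|<1$, where \eqref{factor} holds. Insert a cutoff equal to $1$ on them. Its commutators contribute nothing, so we may permute factors cyclically under the trace. The trace then splits into the logarithmic derivatives of the factors of $\cB$.

The factors $k(N+L_-)$ and $\cM_0^{-1}$ contribute only at $t=0$, and $(1+F)^{-1}$ only on $\cL\cup\{0\}$. The factor $1-RF$ gives $-\partial_k\sum n^{-1}\Tr(RF)^n$. An integration by parts in \eqref{contour} completes the proof.
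\end{proof}

\section{Reflection from the boundary}

We now compute the leading behaviour of $R$, on and off the diagonal. Until Theorem~\ref{t:R}, $k=1/h$ is real and $\fa=\fa_k$. In this case $Pf$ minimizes $\fa$ among functions with trace $f$.

\subsection{Pilot model}

Replace $X$ by the half-plane $y>0$. After a Fourier transform along the boundary and a rescaling, we have to minimize
\[
\int_{y<0}\bigl(|w'|^2+(\xi^2-1)|w|^2\bigr)dy+(\psi(\xi^2+D_y^2)w,w),\qquad w(0)=1 .
\]
Let $n(\xi)>0$ be the minimum and $w_\xi$ the minimizer. Replacing $w$ by $|w|$ does not increase the form, so $w_\xi\ge0$. Since $0\le\psi(\xi^2+\eta^2)-\psi(\eta^2)\le C|\xi|^m$, we have
\begin{equation}\label{holder}
|n(\xi)-n(0)|+\|w_\xi-w_0\|_{L^2}\le C|\xi|^\delta\qquad(|\xi|\le1).
\end{equation}
On the flat cylinder $Y\times\R$ the boundary operator is $n(hD)$, and the minimizer with trace $e^{ijx}$ is $e^{ijx}w_{hj}(y/h)$. The flat reflection coefficient is
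\begin{equation}
r(\xi)=-\frac{n(\xi)+i\sqrt{1-\xi^2}}{n(\xi)-i\sqrt{1-\xi^2}},\qquad|r(\xi)|=1 .
\end{equation}
All these quantities depend only on $m$.

\subsection{General case}

\begin{proposition}\label{p:flat}
The operator $N-n(hD):H_h^{1/2}\to H_h^{-1/2}$ has norm $O(h^\delta)$. For smooth $f\ge0$ and bounded Lipschitz $G$,
\begin{equation}\label{mass}
\|Pf\|_{L^1}=O(h),\qquad\int_{\R^2}G\,Pf=hM\int_YGf+O(h^{1+\delta}),
\end{equation}
where $M=\int w_0\,dy\in(0,\infty)$. The bounds involve finitely many derivatives of $f$.
\end{proposition}

\begin{proof}
Let $\chi$ be a cutoff to the collar of width $h^{1/2}$ around $Y$, with $\chi^2+\tilde\chi^2=1$. By \eqref{levy} and \eqref{nu},
\[
\fa(\chi w)+\fa(\tilde\chi w)=\fa(w)+O(h^{m/2})\|w\|^2 .
\]
Thus cutting off increases $\fa$ by a factor of at most $1+O(h^{m/2})$. The same is true on the cylinder.

For functions supported in the collar, pass to normal coordinates. Pairs with $|p-q|>h^{1/2}$ contribute $O(h^{m/2})\|w\|^2$ to \eqref{levy}. For the other pairs, distances and Jacobians change by a factor $1+O(h^{1/2})$, and so does $\nu_h$, by \eqref{nu}. Hence the two minima agree up to a factor $1+O(h^\delta)$. This is the first claim.

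It follows that $\chi Pf$ almost minimizes the flat form. By coercivity and \eqref{holder},
\begin{equation}\label{L2}
\|\chi Pf-f(x)w_0(y/h)\|_{L^2}=O(h^{1/2+\delta}).
\end{equation}

Next, $Pf\ge0$. Let $d$ be a smooth defining function of $Y$ which is constant near infinity. Put $\Theta=\langle\epsilon d/h\rangle^{\alpha}$, where $0<\alpha<\min(m,1)$. This function equals $1$ on $Y$, has zero normal derivative there, and varies on the scale $h/\epsilon$. By \eqref{nu}, applying $h^2\Delta$ or $\psi(-h^2\Delta)-\psi(0)$ to it gives $O(\epsilon^m)\Theta$. Since $\psi(0)>1$, for a small fixed $\epsilon$ we get
\[
c\int\Theta\,Pf\le\fa(Pf,\Theta)=h(Nf,1)=O(h).
\]
To justify this test function, multiply it by $\langle p/\varrho\rangle^{-2}$ and let $\varrho\to\infty$. The same argument shows that $\int\langle y\rangle^\alpha w_0\,dy<\infty$.

So $Pf$ has mass $O(h^{1+\alpha\delta})$ outside the collar of width $h^{1-\delta}$. Inside this collar, \eqref{L2} and the Cauchy--Schwarz inequality give \eqref{mass}.
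\end{proof}

\begin{proposition}\label{p:jump}
Let $f,g$ be smooth, real, and supported in two fixed disjoint closed subsets of $Y$. Then
\begin{equation}\label{jump}
(Nf,g)=-c_0M^2h^{m+1}\iint K_{xy}f(x)g(y)\,dx\,dy+O(h^{m+1+\delta}).
\end{equation}
\end{proposition}

\begin{proof}
By linearity we may assume $f,g\ge0$. Let $w=Pf$. For $\chi\in C_0^\infty(\R^2)$ equal to $1$ near $\supp f$, put $E(\chi)=\fa((1-\chi)w)^{1/2}$. Since $\fa(w,(1-\chi)^2w)=0$,
\[
E(\chi)^2=h^2\int_{X^c}|\nabla\chi|^2w^2+\tfrac12\iint|\chi(p)-\chi(q)|^2\nu_h(p-q)w(p)w(q)\,dp\,dq .
\]
Let $\chi_0$ be another such cutoff, with $\chi=1$ near $\supp\chi_0$. Split $w=\chi_0w+(1-\chi_0)w$. The term containing $\chi_0w$ twice vanishes. The kernel of the double integral is at most $Ch^m\min(|p-q|^{-m},|p-q|^{-2-m})$. Using $\|w\|_{L^1}=O(h)$, we obtain
\[
E(\chi)^2\le Ch^{m+1}E(\chi_0)+Ch^mE(\chi_0)^2 .
\]
Iterating this with nested cutoffs gives $E(\chi)=O(h^{m+1-\epsilon})$ for every $\epsilon>0$.

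Choose such cutoffs $\chi_1$ for $f$ and $\chi_2$ for $g$, with disjoint supports. The functions $(1-\chi_1)Pf$ and $(1-\chi_2)Pg$ have zero trace. Therefore
\begin{align*}
h(Nf,g)&=\fa(\chi_1Pf,\chi_2Pg)-\fa((1-\chi_1)Pf,(1-\chi_2)Pg)\\
&=-\iint(\chi_1Pf)(p)\,(\chi_2Pg)(q)\,\nu_h(p-q)\,dp\,dq+O(h^{2m+2-2\epsilon}).
\end{align*}
It remains to apply \eqref{nu} and \eqref{mass}.
\end{proof}

\begin{theorem}\label{t:R}
Let $k=\tau+i$ and $h=1/\tau$. Where the cutoffs in $L_\pm$ equal $1$, the symbol of $R$ is $r(hj)+O(h^\delta)$, together with all $x$-derivatives. On compact sets off the diagonal its kernel is
\begin{equation}\label{Rjump}
R(x,y)=c_1h^{m+1}\bigl(K_{xy}+O(h^\delta)\bigr)\quad\text{in }C^\infty,\qquad
c_1=\frac{-2ic_0M^2}{(n(0)-i)^2}\ne0 .
\end{equation}
\end{theorem}

\begin{proof}
We use interpolation. A function which is $O(h^\alpha)$ in one Sobolev space, and bounded in all of them, is $O(h^{\alpha-\epsilon})$ in all of them.

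By Proposition~\ref{p:class}, the symbol of $N$ for bounded $hj$ has bounded derivatives in $x$ and $\log k$. So does its kernel off the diagonal. Hence the remainders in Propositions~\ref{p:flat} and~\ref{p:jump} can be differentiated in these variables, at the cost of decreasing $\delta$. Taylor's formula then extends both results to $k=\tau+i$. The claim about the symbol of $R$ follows from \eqref{R}.

Put $A=N+L_-$ and $A_0=n(0)-i$. Off the diagonal, $A$ has the same kernel as $N$ up to $O(h^\infty)$. By \eqref{holder}, $A^{\pm1}-A_0^{\pm1}$ is $O(h^\delta)$ as a map $H^{l+1}\to H^l$, for every $l$. Hence the same holds for $[A,\chi]$.

Let $f$ be smooth and $u=A^{-1}f$. Take cutoffs $\chi_0,\chi$ on $Y$, nested as in the previous proof. Then
\[
A(1-\chi)u=-(1-\chi)A\chi_0u-[A,\chi](1-\chi_0)u .
\]
The first term on the right is $O(h^{m+1})$. The second is $O(h^\delta)$ times a Sobolev norm of $(1-\chi_0)u$. Finitely many iterations give $(1-\chi)u=O(h^{m+1})$. One more iteration, together with $u=f/A_0+O(h^\delta)$, gives
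\[
(1-\chi)u=c_0M^2A_0^{-2}h^{m+1}(1-\chi)Kf+O(h^{m+1+\delta}).
\]
Finally, $R=-1+A^{-1}(L_--L_+)$. On smooth functions $L_--L_+=-2i+O(h)$, and this operator preserves supports up to $O(h^\infty)$. This proves \eqref{Rjump} in the weak sense, and interpolation gives it in $C^\infty$.
\end{proof}

\section{Main results}

\subsection{From trajectories to the trace formula}

Let $X$ be generic. Consider a billiard path of length $L$ from a foot $p$ to a foot $q$, with vertices $(x_0,\xi_0),\dots,(x_l,\xi_l)$. Let $\iota$ be the number of negative eigenvalues of its Hessian $H$. Its \emph{amplitude} is
\begin{equation}\label{amp}
\alpha=i^{-\iota}\,|C_{\rm path}|^{-1/2}\prod_{0<j<l}r(\xi_j).
\end{equation}
It does not change when the path is reversed.

\begin{lemma}\label{l:chain}
Let $G=FRF\cdots RF$, with $l$ factors $F$ and with microlocal cutoffs near the vertices of the path. For smooth $u$ and $u'$,
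\[
(Gu,u')=(2\pi ih)^{1/2}e^{ikL}\bigl(\alpha\,u(p)\overline{u'(q)}+O(h^\delta)\bigr).
\]
\end{lemma}

\begin{proof}
At vertices with $\xi_j\ne0$ the operator $R$ is $h$-pseudodifferential. If all intermediate vertices are of this kind, the claim follows from \eqref{F}, \eqref{hess} and Theorem~\ref{t:R}, by stationary phase in $x_0,\dots,x_l$.

At an intermediate vertex with $\xi_j=0$, write $R=r(0)+R'+R''$. Here $R'$ and $R''$ are the parts of $R-r(0)$ with frequencies at most $2h^{-1/2-\epsilon}$ and at least $h^{-1/2-\epsilon}$, respectively. The term containing only factors $r(0)$ gives the stated formula, as before.

By \eqref{class}, $R''$ is an $h$-pseudodifferential operator of class $S_{1/2-\epsilon}$. Such operators, and $F$, act on Lagrangian states with amplitudes of this class. The scalar product of two transversal states of this kind is $O(h^{1/2})$. It is $O(h^\infty)$ if one amplitude vanishes within distance $ch^{1/2-\epsilon}$ of the intersection point. This disposes of the terms which contain $R''$ but not $R'$.

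The operator $R'$ is a sum of $O(h^{-1/2-\epsilon})$ operators of rank one,
\[
v\mapsto|Y|^{-1}R'(x,j)\,e^{ijx}(v,e^{ijx}).
\]
By Theorem~\ref{t:R} and \eqref{holder}, $R'(x,j)=O(h^{\delta/3})$ in $C^\infty$, with $\delta$ independent of small $\epsilon$. A term with $\beta\ge1$ factors $R'$ thus splits into products of $\beta+1$ scalar products. Each of them belongs to a subpath joining two feet. It pairs two states which are uniformly transversal, by Remark~\ref{r:set}(iii) and because $hj\to0$. Hence the whole term is
\[
O\bigl(h^{(\beta+1)/2}h^{\beta(-1/2-\epsilon+\delta/3)}\bigr)=O(h^{1/2+\delta/4})
\]
when $\epsilon$ is small.
\end{proof}

Number the normal orbits, and let $\ell_i$ be their lengths. Let $\cA_i^{(n)}$ be the symmetric $2\times2$ matrix, indexed by the feet of orbit $i$, of the amplitudes of the paths which run $n$ times along this orbit. It is diagonal for even $n$ and antidiagonal for odd $n$. We regard $K$ as a matrix indexed by all the feet. Its diagonal entries will never occur.

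\begin{theorem}\label{t:trace}
Let $X$ be smooth and generic. Let $T=n_1\ell_1+\dots+n_J\ell_J$, where $1,\dots,J$ are any distinct normal orbits and all $n_i\ge1$. If $J=1$, assume that $n_1$ is odd. Then $T\notin\cL$, and for $\varphi$ supported near $T$,
\begin{equation}\label{trace}
\int e^{i\lambda t}\varphi(t)\sigma(t)\,dt=\bigl(c_2\lambda^{-m-3/2}\bigr)^Je^{i\lambda T}\bigl(T\varphi(T)\,W+O(\lambda^{-\delta})\bigr).
\end{equation}
Here $c_2=(2\pi i)^{1/2}c_1\ne0$ depends only on $m$, and
\begin{equation}\label{W}
W=\frac1J\sum_{\pi\in S_J}\Tr\Bigl(\cA_{\pi(1)}^{(n_{\pi(1)})}K\cdots\cA_{\pi(J)}^{(n_{\pi(J)})}K\Bigr).
\end{equation}
\end{theorem}

\begin{proof}
By (G1), $T\notin\cL$. By Remark~\ref{r:set}(iii), $T$ is isolated in $\Sigma$. By (G1) again, a closed trajectory of length $T$ runs exactly $n_i$ times along orbit $i$ and uses no other orbit. There are finitely many such trajectories, and each has at least $J$ jumps.

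Localize \eqref{sum} near one of them. At each jump replace $R$ by the smooth kernel \eqref{Rjump}, and expand this kernel in a rapidly convergent series of products $u(x)\overline{u'(y)}$. The trace becomes a sum of products of the expressions in Lemma~\ref{l:chain}.

Each jump, together with the billiard path which follows it, thus contributes $c_2h^{m+3/2}K_{xy}\,\alpha\,e^{ikL}$ to leading order. Trajectories with more than $J$ jumps are of lower order. Those with exactly $J$ jumps run along each orbit in a single block, and \eqref{W} counts each oriented one once. The factor $1/n$ in \eqref{sum} cancels the choice of the initial vertex. Fourier inversion now gives \eqref{trace}.
\end{proof}

\subsection{From the trace formula to the domain}

\begin{theorem}\label{t:main}
Let $0<m<2$. Let $X$ and $X'$ be generic convex plane domains with analytic boundaries of positive curvature. If their fractional Laplacians of order $m$ have the same eigenvalues, counted with multiplicity, then $X$ and $X'$ are congruent.
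\end{theorem}

\begin{proof}
Primes refer to $X'$.

(a) \emph{Matching the orbits.} For $J=n_1=1$ we have $W=2\alpha K_{xy}\ne0$. For $J=2$ and $n_1=n_2=1$, $W$ is a product of two amplitudes and a positive number. So $\sigma$ is singular at $\ell_i$ and at $\ell_i+\ell_j$ for $i\ne j$. By Corollary~\ref{c:poisson}, these numbers belong to $\cL'\cup\Sigma'$.

Suppose $\ell_i\notin\Sigma'$. Then $\ell_i$ is a multiple of one of the lengths in (G1) for $X'$ which is not the length of a normal orbit. By (G1) for $X'$, the numbers $\ell_i+\ell_j$ and $\ell_j$ are multiples of the same length. This contradicts (G1) for $X$.

Hence $\Sigma\subset\Sigma'$, and by symmetry $\Sigma=\Sigma'$. The generators of these free semigroups agree. So the normal orbits of the two domains are matched by their lengths, and all the coefficients $W$ agree. We call a quantity \emph{known} if it is the same for both domains.

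(b) \emph{Invariants of one orbit.} Fix an orbit with feet $x,y$. Let $\alpha_1$ and $\alpha_3$ be its amplitudes for $n=1$ and $n=3$. Let $\alpha_{2,x}$ and $\alpha_{2,y}$ be the two amplitudes for $n=2$. Let $\varrho$ be the product of the coefficients $r(\xi_j)$ along the orbit. By \eqref{hess}, \eqref{Cn} and \eqref{amp},
\[
\alpha_1^2=\frac{\varrho^2}{C},\qquad\alpha_3^2=\frac{\varrho^6r(0)^4}{(4ab-1)C}.
\]
The numbers $\alpha_1K_{xy}$ and $\alpha_3K_{xy}$ are known. Therefore so are $\alpha_1/|\alpha_1|$, $\varrho^4$ and $ab$. Then
\[
|B|K_{xy}^2=|ab-1|\,|\alpha_1K_{xy}|^2
\]
is known too. For a chord it equals $\ell^{-3-2m}$. By (G2), \emph{chords are matched with chords}.

Split the variations of the path $x\to y\to x$ into even and odd ones. This shows that its Hessian is equivalent to $2H\oplus2H_y$. Here $H$ is the Hessian of the orbit, and $H_y$ is its restriction to variations which fix $y$. The indices of $H$ and $H_y$ differ by $0$ or $1$. Hence
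\[
\alpha_{2,x}=r(0)\alpha_1^2\beta_x,\qquad|\beta_x|=|C/2a|^{1/2},\qquad\beta_x\in\R_+\cup i\R_+,
\]
and likewise for $y$, with $b$ in place of $a$.

Take a second orbit, with feet $\tilde x,\tilde y$ and amplitude $\tilde\alpha_1$. For $(n_1,n_2)=(2,1)$,
\[
W=2r(0)\alpha_1^2\tilde\alpha_1\bigl(\beta_xK_{x\tilde x}K_{x\tilde y}+\beta_yK_{y\tilde x}K_{y\tilde y}\bigr).
\]
The argument of the bracket is known. It tells us how many of $\beta_x,\beta_y$ are imaginary. Since $|\alpha_1^2\beta_x\beta_y|=|4ab|^{-1/2}$, the number $\alpha_{2,x}\alpha_{2,y}/\alpha_1^2$ is known.

Let $t$ be a square root of this number, the same for both domains. Choose $w_x,w_y$ so that $w_x^2=\alpha_{2,x}$, $w_y^2=\alpha_{2,y}$ and $w_xw_y=t\alpha_1$. Then
\begin{equation}\label{rankone}
\cA^{(2)}\pm t\cA^{(1)}=e_\pm e_\pm^{T},\qquad e_\pm=w_x\delta_x\pm w_y\delta_y .
\end{equation}

(c) \emph{Distances between the feet.} For vectors $e,f$ as in \eqref{rankone} which belong to different orbits, put $Q_{ef}=e^TKf$. By (G4), $Q_{ef}\ne0$. The coefficient \eqref{W} is linear in each matrix $\cA_i^{(n_i)}$. So the cases $J=2,3$ with $n_i\in\{1,2\}$ show that
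\[
Q_{ef}^2\qquad\text{and}\qquad Q_{ef}Q_{fg}Q_{ge}
\]
are known.

Thus $Q'_{ef}=\epsilon_{ef}Q_{ef}$, with signs $\epsilon_{ef}$ whose product around every triangle is $1$. The simplicial complex spanned by vectors of different orbits is a join of more than two two-point sets, so it is simply connected. Hence $\epsilon_{ef}=\epsilon_e\epsilon_f$ for some signs $\epsilon_e$.

Changing the signs of $e_+$ and $e_-$ only interchanges the vectors $w_x\delta_x$ and $w_y\delta_y$ or changes their signs. We obtain a bijection $p\mapsto p'$ of the feet, compatible with the matching of orbits, such that $|w_pw_q|K_{pq}=|w'_{p'}w'_{q'}|K_{p'q'}$. In other words, there are numbers $u_p>0$ with
\begin{equation}\label{conf}
|p'-q'|=u_pu_q\,|p-q|\qquad\text{for $p,q$ on different orbits.}
\end{equation}

(d) \emph{A M\"obius map.} There are infinitely many normal orbits (Proposition~\ref{p:inf}) and finitely many chords. Choose feet $p_0,\dots,p_3$ on four different orbits which are not chords. Invert the first plane at $p_0$ and the second at $p_0'$.

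By \eqref{conf}, the distances between the inverted feet of different orbits, other than the orbit of $p_0$, are now proportional, with the ratio $u_{p_0}^{-2}$. By (G3), the images of $p_1,p_2,p_3$ are not collinear. A point is determined by its distances to three such points. Hence there is a M\"obius map $\Psi$, possibly reversing orientation, with $\Psi(p)=p'$ for all feet outside the four chosen orbits.

The closed analytic curves $\Psi(Y)$ and $Y'$ on the Riemann sphere have infinitely many common points. Therefore they coincide.

(e) \emph{The map is an isometry.} The domain $X$ has at least two chords, $xy$ and $\tilde x\tilde y$, which realize its diameter and its width (see Proposition~\ref{p:inf}). The normals at the ends of a chord are opposite. So the ends of the two chords interlace, and the chords cross at a point $O\in X$.

The line $xy$ is orthogonal to $Y$ at $x$. Its image is therefore a circle or line through $x'$ and $y'$ which is orthogonal to $Y'$ at $x'$. By (b), $x'y'$ is a chord, so the image is the line $x'y'$. The same holds for the second chord. Hence $\Psi^{-1}(\infty)$ is either $O$ or $\infty$.

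In the first case,
\[
|\Psi p-\Psi q|=\frac{c\,|p-q|}{|p-O|\,|q-O|}.
\]
Matched chords have equal lengths, so $|x-O|\,|y-O|=c=|\tilde x-O|\,|\tilde y-O|$. The four feet then lie on a circle, contrary to (G3).

Thus $\Psi$ is a similarity. It preserves the length of a chord, so it is an isometry.
\end{proof}

\subsection{Discussion}

Theorem~\ref{t:main} requires both domains to be generic. The following questions remain open here.

\begin{problem}
Is a generic analytic domain determined among all domains? The difficulty is that contributions of equal length might cancel in the other domain.
\end{problem}

\begin{problem}
Are the feet dense in $Y$ for a residual set of smooth domains? Analyticity was used only in the last two sentences of step (d), and density of the feet would serve equally well there. A positive answer would therefore extend Theorem~\ref{t:main} to generic smooth domains.
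\end{problem}

\begin{problem}
Extend the results to nonconvex domains, to higher dimensions, and to orders $m>2$ which are not even integers.
\end{problem}

\appendix
\section{Appendices}\label{app}

\subsection{Generic domains}

For $\epsilon>0$, consider the Banach space of real $2\pi$-periodic functions which extend holomorphically to $|\Im\theta|<\epsilon$ and continuously to the closed strip. Let $\mathcal U_\epsilon$ be its open subset $\{S:S+S''>0\}$. We identify $S$ with the domain whose support function it is. Every domain with analytic boundary of positive curvature belongs to some $\mathcal U_\epsilon$.

\begin{proposition}\label{p:gen}
Generic domains form a residual, and hence dense, subset of $\mathcal U_\epsilon$.
\end{proposition}

\begin{proof}
To a domain with $n$ distinct marked boundary points, assign their positions, tangents and curvatures, and the perimeter. These data are equivalent to the values $\theta_i,S(\theta_i),S'(\theta_i),S''(\theta_i)$ and $\int S$. The assignment is therefore a submersion.

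Take a submanifold of codimension at least $n+1$ in the space of data. Its preimage projects to $\mathcal U_\epsilon$ by a Fredholm map of negative index. By the Sard--Smale theorem the image is meagre.

Now mark all the vertices of finitely many periodic or normal orbits. There are countably many combinatorial patterns. One reflection law at each marked point expresses its tangent through the positions. These are $n$ conditions, and they leave the positions, the curvatures and the perimeter free. So any further nontrivial analytic relation among the free variables holds only for a meagre set of domains.

First suppose that a vertex $p$ occurs with two different unordered pairs of neighbours $\{q_1,q_2\}$ and $\{q_3,q_4\}$. (A foot has the pair $\{q,q\}$.) Then
\[
\arg(q_1-p)+\arg(q_2-p)-\arg(q_3-p)-\arg(q_4-p)\in2\pi\mathbb Z .
\]
This is a nontrivial relation. Hence, outside a meagre set, different primitive orbits have no common vertex, and no normal orbit visits a vertex twice.

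For such patterns, a failure of (G1) is a nontrivial relation between the positions and the perimeter. A failure of (G3) is a nontrivial relation between the positions.

The entry $B$ is positive for a chord. For any other normal orbit it is a nonconstant polynomial in the curvatures at the intermediate vertices. Moreover $a=a_0-B\varkappa(x)$ and $b=b_0-B\varkappa(y)$, where $a_0,b_0,B$ do not involve the curvatures at the feet. Where $B\ne0$, we can thus use $a$ and $b$ as free variables, independently for different orbits. So failures of (G2) and (G4) are nontrivial relations as well.
\end{proof}

\subsection{Existence of normal orbits}

\begin{proposition}\label{p:inf}
A generic domain has at least two chords and infinitely many normal orbits.
\end{proposition}

\begin{proof}
The diameter and the width are realized by chords. The Hessian of the diameter chord is nonpositive. For the width chord, of length $\ell$, the second derivative test for $S(\theta)+S(\theta+\pi)$ gives $\varkappa(x)^{-1}+\varkappa(y)^{-1}\ge\ell$. Hence
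\[
C=\varkappa(x)\varkappa(y)\bigl(\ell-\varkappa(x)^{-1}-\varkappa(y)^{-1}\bigr)\le0 .
\]
By (G2), $C<0$. So this Hessian is indefinite, and the two chords differ.

Consider the path which runs $n$ times along a chord. For the diameter its Hessian has no positive eigenvalue. For the width, the number of positive eigenvalues tends to infinity with $n$. To see this, repeat a positive vector of the chord on long blocks of vertices, separated by zeros.

Lift the billiard map to the strip $\R\times(-1,1)$. Let $\Gamma_n$ be the image of the line $\Gamma_0=\{\xi=0\}$ under its $n$-th power, parametrized by the initial point $x$. This is an embedded curve. Let $\Theta_n(x)$ be the angle of its tangent, lifted continuously along the iterations.

The billiard map is a twist map. So $|\Theta_n(x)|/\pi$ equals, up to a bounded error, the number of sign changes of the Jacobi field $(\partial x_j/\partial x)_{0\le j\le n}$. For the paths above, Sturm's theorem for tridiagonal matrices identifies this number, up to $1$, with the number of positive eigenvalues of the Hessian. Therefore the values of $\Theta_n$ at a foot of the diameter and at a foot of the width differ by an amount which tends to infinity.

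Suppose that there are only finitely many feet. The curve $\Gamma_n$ meets $\Gamma_0$ only at parameters $x$ which are feet. The arc between two consecutive intersections, together with a segment of $\Gamma_0$, is a Jordan curve. By the theorem on turning tangents, $\Theta_n$ changes by at most $4\pi$ along this arc. The difference above is then bounded, a contradiction.
\end{proof}

\section*{Comments}

Weyl's law for $\Lambda$ is due to Blumenthal and Getoor \cite{BG}. The boundary term was found for the heat trace by Ba\~nuelos and Kulczycki \cite{BK}, and for eigenvalue sums by Frank and Geisinger \cite{FG}. Ivrii \cite{Iv} obtained it for the counting function under a non-periodicity condition.

The paper \cite{Iv} was our starting point. It studies the reflection of singularities and asks for the phase shift at a reflection. It also notes that nonlocality should make different parts of the boundary interact. Theorem~\ref{t:R} describes both effects for convex plane domains. An integral formula for the phase shift on the half-line is due to Kwa\'snicki \cite{Kw}; we do not need it. For recent results on the interval see Zhang \cite{Zh}. We know of no earlier trace formula for $\Lambda$ at nonzero times in two or more dimensions.

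For the Laplacian, Kac's question \cite{Ka} has a negative answer for nonconvex polygons \cite{GWW}. The closest positive result is Zelditch's theorem \cite{Ze}. It determines an analytic domain with a mirror symmetry within a generic class of such domains. Hezari and Zelditch \cite{HZ} proved uniqueness for ellipses of small eccentricity. That nonlocality can make an inverse problem easier is known from the fractional Calder\'on problem \cite{GSU}. There, however, the data are exterior measurements and not eigenvalues.

Several ideas are borrowed. The splitting \eqref{psi} into a Helmholtz part and a Stieltjes part is central in \cite{Kw}. Expansions in a boundary transfer operator such as $RF$ go back to Balian and Bloch and to Bogomolny \cite{Bo}. Geodesics orthogonal at both ends also govern Kuznecov-type sums \cite{Ze92}. Step (c) in the proof of Theorem~\ref{t:main} is the familiar recovery of a symmetric matrix from its cycle products. The proof of Proposition~\ref{p:gen} follows the multijet method of Petkov and Stoyanov \cite{PS}.

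\end{document}
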